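\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ai}{{\rm Ai}}
\newcommand{\Bi}{{\rm Bi}}
\newcommand{\e}{\epsilon}

\begin{document}

\noindent
{\bf Increasing subsequences under a hyperbola and the persistence
probability of the Airy process}

\begin{quote}\small
We consider the probability that the Airy$_2$ process stays below a level $s$
throughout an interval of length $T$. For every real $s$ it is shown to be
asymptotic to $C(s)T^{-\Xi(s)^2}e^{-\kappa(s)T}$ as $T\to\infty$. Here
$\pi\Xi(s)$ is the argument of $\Bi(s)+i\Ai(s)$, $\kappa$ is the integral of
$\Xi$, and $C$ is given explicitly in terms of the Barnes $G$-function.
The proof starts from the longest increasing subsequence of the Poisson points
under a hyperbola. Its distribution, which generalizes a hard edge gap
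probability, is evaluated in terms of the zeros of the Bessel function in its
order, and is then followed through the hard-to-soft edge transition.
A Gumbel law for the maximum of the Airy$_2$ process is a corollary.
\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
Let points be placed in the positive quadrant by a Poisson process of unit
intensity, and write $L(u,v)$ for the largest number of them on an up/right
path from $(0,0)$ to $(u,v)$. This is the length of the longest increasing
subsequence of a random permutation whose size is Poisson with mean $uv$.
Throughout we put $\e=\theta^{-1/6}$. Baik, Deift and Johansson \cite{BDJ99}
proved that $\e(L(\sqrt\theta,\sqrt\theta)-2\sqrt\theta)$ converges in law, as
$\theta\to\infty$, to the GUE Tracy--Widom distribution $F_2$. Borodin and
Forrester \cite{BF03} derived this in two steps. The first is the identity
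\begin{equation}\label{1.1}
\Pr\big(L(\sqrt\theta,\sqrt\theta)\le a\big)=E_2^{\rm hard}(4\theta;a),
\end{equation}
whose right hand side is the hard edge gap probability built from Bessel
functions of order $a$. The second is the hard-to-soft edge transition, in
which order and argument grow together and the Bessel functions become Airy
functions.

The limit law extends to a moving endpoint. As $\theta\to\infty$,
\begin{equation}\label{1.2}
\e\Big(L(\sqrt\theta e^{\e r},\sqrt\theta e^{-\e r})-2\sqrt\theta\Big)
\longrightarrow {\cal A}(r)
\end{equation}
in law, in the topology of uniform convergence for $r$ in compact sets, where
${\cal A}$ is the stationary Airy$_2$ process. The process was introduced by
Pr\"ahofer and Spohn \cite{PS02}, and hyperbolas were considered in
\cite{BO06}. In the stated topology (\ref{1.2}) is a special case of the
convergence of Poisson last passage times to the directed landscape
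\cite{DV21}. The subject of this paper is the persistence probability
\begin{equation}\label{1.3}
p(s;T):=\Pr\big({\cal A}(r)\le s\ \hbox{ for all }0\le r\le T\big).
\end{equation}

Takeuchi and Sano \cite{TS12} measured the corresponding quantity for
interfaces growing in turbulent liquid crystals, and observed exponential decay
in $T$. Ferrari and Frings \cite{FF13}, using the continuum statistics of
Corwin, Quastel and Remenik \cite{CQR13}, expressed (\ref{1.3}) as a Fredholm
determinant. They did the same for the Airy$_1$ process, which describes flat
growth, and computed its decay rate numerically. For the Airy$_1$ process the
rate was later found exactly by Ferrari and Liu \cite{FL24}, with a proof for
thresholds at least $3/2$. For the Airy$_2$ process we know of no proof of a
formula for the rate, at any threshold. The closest work is that of Gauti\'e,
Le Doussal, Majumdar and Schehr \cite{GLMS19}. They identified the decay rate
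for $N$ Dyson Brownian motions below a boundary with the ground state energy of
$N$ fermions next to a wall, and studied this energy for large $N$. There the
long time limit is taken first, whereas (\ref{1.3}) requires the opposite order.

We will determine the asymptotics of (\ref{1.3}) for all real $s$, up to and
including the constant factor. Put
\begin{equation}\label{1.4}
{\cal M}^2=\Ai^2+\Bi^2,\qquad \rho={1\over\pi^2{\cal M}^2},\qquad
\Xi(s)=\int_s^\infty\rho(t)\,dt,\qquad \kappa(s)=\int_s^\infty\Xi(t)\,dt .
\end{equation}
Since the Wronskian of $\Ai$ and $\Bi$ is $1/\pi$, the function $\pi\Xi$ is the
continuous argument of $\Bi+i\Ai$ which vanishes at $+\infty$. The result is
\begin{equation}\label{1.5}
p(s;T)\sim C(s)\,T^{-\Xi(s)^2}e^{-\kappa(s)T},\qquad T\to\infty,
\end{equation}
where, with $G$ the Barnes function,
\begin{align}\label{1.6}
\log C(s)={}&2\log G(1+\Xi(s))-\Xi(s)\log 2\pi
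+\int_s^\infty\rho(t)\log{\rho(s)\over\rho(t)}\,dt\nonumber\\
&-2\Xi(s)\int_s^\infty\rho(t)\log(t-s)\,dt
+\int_s^\infty\!\!\int_s^\infty\rho(t)\rho(t')\log|t-t'|\,dt\,dt' .
\end{align}
Thus the decay is not purely exponential. At the mean $s\approx-1.771$ of $F_2$
one finds $\kappa\approx0.85$ and $\Xi^2\approx0.54$; the rate reported in
\cite{TS12} for circular interfaces is close to $0.9$. Our estimate is uniform
enough in $s$ to give a Gumbel law for the maximum of ${\cal A}$ on $[0,T]$,
the leading order of which was found by Basu and Bhattacharjee \cite{BB24}.

The proof, like that of \cite{BF03}, passes from an exact Poissonized formula
to the soft edge. We extend the left hand side of (\ref{1.1}) from a point to an arc of
a hyperbola, in a form which displays the dependence on the length of the arc,
and we carry the resulting sum through the transition. Its leading term tends
to zero like a power of $\theta$. This is an instance of Anderson's
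orthogonality catastrophe \cite{An67}; see \cite{Ge15} for a rigorous treatment
of a point interaction by a product formula. The loss is made up by an unbounded
number of further terms, which produce the power of $T$, as in the X-ray edge
problem \cite{ND69}. The idea of summing such terms with the normalization
identity for the $z$-measures \cite{KOV93} is taken from the form factor
approach of Kitanine et al.\ \cite{KKMST11}.

Section 2 contains the exact formula. In Section 3 it is rewritten as a sum over
particles and holes, and we prove a lemma which compares such sums. The
transition is carried out, and (\ref{1.5}) is proved, in Section 4.

\section{The Poissonized probability and the zeros of the Bessel function}
For an integer $a\ge0$ and $\tau\ge0$ define
\begin{equation}\label{2.1}
P_a(\theta,\tau):=\Pr\big(L(\sqrt\theta e^{\alpha},\sqrt\theta e^{-\alpha})\le a
\ \hbox{ for all }0\le\alpha\le\tau\big).
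\end{equation}
For $\tau=0$ this is the hard edge gap probability (\ref{1.1}).

All the Bessel functions $J_\mu,Y_\mu$ below have argument $2\sqrt\theta$ and
are regarded as functions of the order. For real $\mu$ write
$$
J_\mu=M(\mu)\sin\pi\xi(\mu),\qquad Y_\mu=-M(\mu)\cos\pi\xi(\mu),
$$
with $M>0$, $\xi$ continuous and $\xi(+\infty)=0$. Put
$I(\mu)=\int_0^\infty K_0(4\sqrt\theta\sinh u)e^{2\mu u}du$. The integrals of
Nicholson and Watson \cite[\S13.73]{Wa44} state that
$J_\mu^2+Y_\mu^2=4\pi^{-2}(I(\mu)+I(-\mu))$ and
$J_\mu\partial_\mu Y_\mu-Y_\mu\partial_\mu J_\mu=-4\pi^{-1}I(-\mu)$. Hence
\begin{equation}\label{2.2}
M(\mu)^2={4\over\pi^2}\big(I(\mu)+I(-\mu)\big),\qquad
\xi'(\mu)=-{I(-\mu)\over I(\mu)+I(-\mu)} .
\end{equation}
So $M$ is even, $-1<\xi'<0$, and $\xi'(\mu)+\xi'(-\mu)=-1$. It follows that
$$
g(\mu):=\mu+\xi(\mu)=\xi(-\mu),\qquad J_{-\mu}=M(\mu)\sin\pi g(\mu),
$$
and that $g$ increases from $0$ to $\infty$ with $0<g'<1$. The real zeros of
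$J_{-\mu}$ are therefore simple, and are the points $\mu_1<\mu_2<\cdots$ given by
$g(\mu_k)=k$. They satisfy
\begin{equation}\label{2.3}
\delta_k:=k-\mu_k=\xi(\mu_k)>0,\qquad \mu_{k+1}-\mu_k>1 .
\end{equation}

\begin{prop}\label{p1}
For a set $S$ of $a$ positive integers let
$E(S)=\theta-a(a+1)/2+\sum_{k\in S}\mu_k$ and
\begin{equation}\label{2.4}
W(S)=e^{-\theta}\theta^{a(a+1)/2}
\prod_{k,l\in S,\ k<l}(\mu_l-\mu_k)^2\prod_{k\in S}w_k,\qquad
w_k={\theta^{-\mu_k}\over g'(\mu_k)\,\Gamma(a+1-\mu_k)^2}.
\end{equation}
Then
\begin{equation}\label{2.5}
P_a(\theta,\tau)=\sum_{|S|=a}W(S)e^{-\tau E(S)} .
\end{equation}
\end{prop}

\noindent Proof. \quad
Apply the Robinson--Schensted correspondence to the points in the rectangle with
corners $(0,0)$ and $(\sqrt\theta e^\alpha,\sqrt\theta e^{-\alpha})$. The
resulting Young diagram $\lambda$ has first row $L$. By \cite{BO06}, as $\alpha$
increases it performs a stationary Markov chain with invariant measure
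$$
\Omega(\lambda)^2,\qquad
\Omega(\lambda)=e^{-\theta/2}\theta^{|\lambda|/2}{\dim\lambda\over|\lambda|!}.
$$
The chain jumps to a diagram $\tilde\lambda$ with one more box at rate
$\theta\dim\tilde\lambda/(|\tilde\lambda|\dim\lambda)$, and to one with one box
fewer at rate $|\lambda|\dim\tilde\lambda/\dim\lambda$. Both rates equal
$\sqrt\theta\,\Omega(\tilde\lambda)/\Omega(\lambda)$, and the total rate is
$\theta+|\lambda|$. The chain is invariant under transposition, so $P_a$ is also
the probability that it has at most $a$ rows during $[0,\tau]$. Summing over the
sequences of jumps gives
$$
P_a(\theta,\tau)=\langle\Omega,e^{-\tau H}\Omega\rangle,\qquad
H=\theta+|\lambda|-\sqrt\theta\,{\sf N}.
$$
Here the inner product is that of $\ell^2$ on diagrams with at most $a$ rows, and
${\sf N}$ is the adjacency matrix of Young's lattice on this set, which is
bounded.

The coordinates $x_i=\lambda_i+a+1-i$ identify this space with the $a$th exterior
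power of $\ell^2(\{1,2,\dots\})$. Then $H$ is $\theta-a(a+1)/2$ plus the sum over
the $a$ coordinates of the operator
$$
(H_1f)(x)=xf(x)-\sqrt\theta\,\big(f(x+1)+f(x-1)\big),\qquad f(0)=0 .
$$
This operator is self-adjoint with compact resolvent. For any complex $\mu$ the
sequence $J_{x-\mu}$ solves the eigenvalue recurrence and is square summable. By
constancy of the Wronskian it is the only such solution, up to a factor. Thus
the eigenvalues of $H_1$ are exactly the zeros of $J_{-\mu}$. In particular
these zeros are all real, so they are the $\mu_k$.

Summation by parts in the recurrence gives
$$
\sum_{x\ge1}J_{x-\mu_k}^2=-\sqrt\theta\,J_{1-\mu}\,\partial_\mu J_{-\mu}
\Big|_{\mu=\mu_k}.
$$
At $\mu=\mu_k$ we have $|\partial_\mu J_{-\mu}|=\pi Mg'$ and $|Y_{-\mu}|=M$.
Moreover $-J_{1-\mu}$ is there the derivative of $J_{-\mu}$ in its argument, so
the Wronskian of $J$ and $Y$ gives $|J_{1-\mu}|=1/(\pi\sqrt\theta M)$. The squared
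norm of the $k$th eigenvector is therefore $g'(\mu_k)$.

The determinant formula for $\dim\lambda$ reads
$\Omega(\lambda)=\pm e^{-\theta/2}\det[\phi_j(x_i)]_{i,j=1}^a$, where
$\phi_j(x)=\theta^{(x-j)/2}/(x-j)!$ and the sign depends only on $a$. From the
power series of the Bessel function,
$$
\sum_{x\ge1}\phi_j(x)J_{x-\mu}={\theta^{(j-\mu)/2}\over\Gamma(j+1-\mu)} .
$$
Now $\Gamma(a+1-\mu)/\Gamma(j+1-\mu)$ is a polynomial in $\mu$ of degree $a-j$
with leading coefficient $\pm1$. By the Cauchy--Binet and Vandermonde formulas,
the squared inner product of $\Omega$ with the normalized eigenvector of $H$
labelled by $S$ is $W(S)$. The eigenvalue is $E(S)$, and (\ref{2.5}) follows.
\hfill$\square$

\medskip
Write $S_0=\{1,\dots,a\}$, $Z_a=W(S_0)$ and $\nu_a=E(S_0)$. A general set
$S=\{k_1>\cdots>k_a\}$ will be labelled by the partition with parts
$\lambda_i=k_i-(a+1-i)$. By (\ref{2.5}) at $\tau=0$ and by (\ref{2.3}),
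\begin{equation}\label{2.6}
\sum_SW(S)\le1,\qquad E(S)\ge\nu_a+|\lambda| .
\end{equation}

\begin{cor}\label{c1}
We have $P_a(\theta,\tau)\le e^{-\tau\nu_a}$ and $\nu_a=\sum_{k>a}\delta_k$.
For fixed $\theta$, $Z_a\to1$ as $a\to\infty$.
\end{cor}

\noindent Proof. \quad
The inequality follows from (\ref{2.6}). Since $Z_a>0$ and $P_a\le1$ for all
$\tau$, we have $\nu_a\ge0$, and hence
$P_a(\theta,1)\le Z_ae^{-\nu_a}+(1-Z_a)e^{-1}$. The left hand side tends to $1$ as
$a\to\infty$, which forces $Z_a\to1$ and $\nu_a\to0$. Finally
$\nu_{a-1}-\nu_a=\delta_a$. \hfill$\square$

\section{The probability as a sum over particles and holes}
In the transition only the zeros $\mu_k$ with $k$ near $a$ or larger have a
simple limiting description. We begin by eliminating the others. Square brackets
denote divided differences, so that
$g[\mu',\mu]=(g(\mu')-g(\mu))/(\mu'-\mu)>0$.

\begin{lemma}\label{l1}For an integer $b\ge0$ and real $\mu$,
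\begin{equation}\label{3.1}
\Pi_b(\mu):=\prod_{k=1}^b(\mu-\mu_k)
={\theta^{\mu/2}\Phi_b(\mu)\over\Gamma(g(\mu)-b)},\qquad
\Phi_b(\mu):=\pi M(\mu)\lim_{N\to\infty}N^{\xi(\mu)}\prod_{k=b+1}^Ng[\mu_k,\mu].
\end{equation}
The function $\Phi_b$ is positive, and its logarithm may be differentiated term
by term.
\end{lemma}

\noindent Proof. \quad
By Corollary \ref{c1}, $\sum_k\delta_k=\nu_0=\theta$. Locally uniformly in $\mu$
we have $\log g[\mu_k,\mu]=-\xi(\mu)/k+O(k^{-2}+\delta_k)$, and likewise for the
derivative. This proves the last sentence. Next,
$$
\theta^{\mu/2}J_{-\mu}={1\over\Gamma(1-\mu)}\prod_{k\ge1}{\mu_k-\mu\over k-\mu}.
$$
Indeed both sides are entire, with simple zeros exactly at the $\mu_k$. After
multiplication by $\Gamma(1-\mu)$ both tend to $1$ uniformly on the circles
$|\mu|=N+\frac12$, the left hand side by its power series in $\theta$. So their
quotient is $1$. Rearranging, for generic real $\mu$,
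$$
\theta^{-\mu/2}\Pi_b(\mu)=(-1)^bM(\mu)\sin\pi g(\mu)\;\Gamma(b+1-\mu)
\prod_{k>b}\Big({k-\mu\over k-g(\mu)}\,g[\mu_k,\mu]\Big).
$$
The product of $(k-\mu)/(k-g(\mu))$ over $b<k\le N$ is asymptotic to
$N^{\xi(\mu)}\Gamma(b+1-g(\mu))/\Gamma(b+1-\mu)$. The reflection formula now gives
(\ref{3.1}), and continuity extends it to all real $\mu$. \hfill$\square$

\medskip
A first consequence is a formula for the ratio of successive leading terms. From
(\ref{2.4}) and then (\ref{3.1}),
\begin{equation}\label{3.2}
{Z_k\over Z_{k-1}}
={\theta^{\delta_k}\over g'(\mu_k)\Gamma(1+\delta_k)^2}
{\Pi_{k-1}(\mu_k)^2\over\Pi_{k-1}(k)^2}
={1\over g'(\mu_k)}\,{\Gamma(1+\xi(k))^2\over\Gamma(1+\delta_k)^2}\,
{\Phi_{k-1}(\mu_k)^2\over\Phi_{k-1}(k)^2}.
\end{equation}

For the other terms, fix an integer $j\ge0$ and put $b=a+j$ and
$\gamma_k=\delta_k-j$. We suppose that $\gamma_b>-1$, so that $w_k>0$ for
$k\le b$. A set $S$ is specified by its particles, which are its elements
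$k=b+\frac12+x$ above $b$, and by its holes, which are the integers
$k=b+\frac12-y$ in $\{1,\dots,b\}$ that it omits. Let $U$ and $V$ be the sets of
positive half-integers $x$ and $y$ so obtained. Then
\begin{equation}\label{3.3}
|V|=|U|+j,\qquad |\lambda|=\sum_{x\in U}x+\sum_{y\in V}y-{j^2\over2},\qquad
(|U|+|V|)^2\le4|\lambda|+2j^2 .
\end{equation}
The set $S_0$ corresponds to $U=\emptyset$ and
$V=V_0:=\{\frac12,\dots,j-\frac12\}$.

Regrouping the factors of the Vandermonde product shows that, up to a factor
independent of $S$,
\begin{equation}\label{3.4}
W(S)\propto{\Delta({\rm particles})^2\,\Delta({\rm holes})^2\over
\prod_{k\ {\rm particle},\ l\ {\rm hole}}(\mu_k-\mu_l)^2}
\prod_{x\in U}A_x\prod_{y\in V}B_y .
\end{equation}
Here $\Delta$ is the Vandermonde product of the nodes $\mu_k$ concerned,
$A_x=w_k\Pi_b(\mu_k)^2$ for a particle, and $B_y=1/(w_k\Pi_b'(\mu_k)^2)$ for a
hole. This regrouping is valid for any distinct nodes and any weights which are
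nonzero at the first $b$ nodes. In our case Lemma \ref{l1} gives
\begin{equation}\label{3.5}
A_x={\Phi_b(\mu_k)^2\over g'(\mu_k)}\,{\sin^2\pi\gamma_k\over\pi^2}\,
{\Gamma(x+\frac12-\gamma_k)^2\over\Gamma(x+\frac12)^2},\qquad
B_y={1\over\Phi_b(\mu_k)^2g'(\mu_k)}\,
{\Gamma(y+\frac12+\gamma_k)^2\over\Gamma(y+\frac12)^2},
\end{equation}
where $k=b+\frac12+x$ and $k=b+\frac12-y$ respectively.

When the $\delta_k$ are replaced by a constant $\delta=j+\gamma>0$, the sum can
be evaluated. Take the nodes to be the integers $k$, with weights
$\Gamma(k)^{-2}\Gamma(a+1-k+\delta)^{-2}$. Then (\ref{3.5}) is replaced by
\begin{equation}\label{3.6}
A^0_x={\sin^2\pi\gamma\over\pi^2}\,
{\Gamma(x+\frac12-\gamma)^2\over\Gamma(x+\frac12)^2},\qquad
B^0_y={\Gamma(y+\frac12+\gamma)^2\over\Gamma(y+\frac12)^2}.
\end{equation}
On the other hand, by the hook length formula, the weight of $S$ divided by that
of $S_0$ is now
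$$
m_\delta(\lambda)=\prod_{\square\in\lambda}
{(\delta-c(\square))^2\over h(\square)^2},
$$
with $c$ the content and $h$ the hook length. Summing over all partitions,
\begin{equation}\label{3.7}
\sum_\lambda m_\delta(\lambda)e^{-\tau|\lambda|}=(1-e^{-\tau})^{-\delta^2},
\qquad\tau>0 .
\end{equation}
This is the normalization of the $z$-measures \cite{KOV93}. For integer $\delta$
it is the Cauchy identity in $\delta$ equal variables \cite{Ma95}, and it extends
to all $\delta$ because each coefficient of $e^{-\tau n}$ is a polynomial in
$\delta$.

It remains to control the effect of changing the weights. For an integer $K>j$
let $X=\{\frac12,\dots,K-\frac12\}$ and
\begin{equation}\label{3.8}
D(A,B)=\sum_{U,V\subset X,\ |V|=|U|+j}
{\Delta(U)^2\Delta(V)^2\over\prod_{x\in U,\,y\in V}(x+y)^2}
\prod_{x\in U}A_x\prod_{y\in V}B_y .
\end{equation}
The point of the next lemma is that its bound does not depend on $K$.

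\begin{lemma}\label{l2}
Let $-0.3\le\gamma\le0.8$. Suppose that for $x,y\in X$
$$
0\le A_x,\tilde A_x\le C_0x^{-2\gamma},\qquad
0<B_y,\tilde B_y\le C_0y^{2\gamma},
$$
$$
|A_x-\tilde A_x|\le\eta\,(x/K)^{0.9}x^{-2\gamma},\qquad
|\log(B_y/\tilde B_y)|\le\eta\,(y/K)^{0.9}.
$$
Then $|\log D(A,B)-\log D(\tilde A,\tilde B)|\le C_1\eta$, where $C_1$ depends
only on $C_0$ and $j$.
\end{lemma}

\noindent Proof. \quad
By continuity we may take all weights positive. The terms of (\ref{3.8}), divided
by $D$, form a probability measure, and
\begin{equation}\label{3.9}
{\partial\log D\over\partial A_x}={\Pr(x\in U)\over A_x},\qquad
{\partial\log D\over\partial\log B_y}=\Pr(y\in V).
\end{equation}
Put $Q(z)=\prod_{y\in X}(z+y)$. By the regrouping (\ref{3.4}), this measure is the
orthogonal polynomial ensemble of $K-j$ points on $X\cup(-X)$ with weights
$\omega(x)=A_x/Q(x)^2$ and $\omega(-y)=1/(B_yQ'(-y)^2)$. In the ensemble with $n$
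points, the node $z$ is occupied with probability
$$
\chi_n(z)=\max_{\deg f<n}{\omega(z)f(z)^2\over\sum_{z'}\omega(z')f(z')^2},
$$
by the extremal property of the Christoffel--Darboux kernel. These numbers
increase with $n$, and their sum over $z$ is $n$.

If $\deg f<K$, Lagrange interpolation at the nodes $-X$ and the Cauchy--Schwarz
inequality bound $f(x)^2$ by
$Q(x)^2\sum_yB_y(x+y)^{-2}\cdot\sum_y\omega(-y)f(-y)^2$. Therefore
$$
\Pr(x\in U)=\chi_{K-j}(x)\le A_x\sum_{y\in X}{B_y\over(x+y)^2}.
$$
For the holes, let $i=0$ if $\gamma\le0.3$ and $i=1$ otherwise. We bound
$\chi_{K+i}(-y)$ from below by choosing $f(z)=z^iQ(z)/(z+y)$, and obtain
$$
\Pr(y\in V)\le B_y\sum_{x\in X}{A_x\,(x/y)^{2i}\over(x+y)^2}
+\big(\chi_{K+i}(-y)-\chi_{K-j}(-y)\big).
$$
The bracketed terms are nonnegative and have sum at most $j+1$.

Now join $A$ to $\tilde A$ and $\log B$ to $\log\tilde B$ linearly, which
preserves the upper bounds on the weights. By (\ref{3.9}), the derivative of
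$\log D$ along this path has modulus at most
$$
\eta\big(C_0\Sigma(2\gamma)+C_0^2\Sigma(2i-2\gamma)+j+1\big),\qquad
\Sigma(\beta):=\sum_{x,y\in X}\Big({x\over K}\Big)^{0.9}{(y/x)^\beta\over(x+y)^2}.
$$
Both values of $\beta$ lie in $[-0.6,1.6]$. In that range
$(y/x)^\beta\le(y/x)^{-0.6}+(y/x)^{1.6}$, so the sum over $y$ is
$O(x^{-1}(K/x)^{0.6})$. Hence $\Sigma(\beta)$ is bounded by an absolute constant.
\hfill$\square$

\section{The hard-to-soft edge transition}
We can now prove (\ref{1.5}), in the following more precise form.

\begin{thm}\label{t1}
Let $\Xi$, $\kappa$ and $C$ be given by (\ref{1.4}) and (\ref{1.6}). For all real
$s$ and all $T\ge0$ we have $p(s;T)\le e^{-\kappa(s)T}$. For each real $s_0$, as
$T\to\infty$,
\begin{equation}\label{4.1}
p(s;T)=C(s)\,T^{-\Xi(s)^2}e^{-\kappa(s)T}
\Big(1+O\Big({(\log T)^2\over T}\Big)\Big)
\end{equation}
uniformly for $s_0\le s<\log T$.
\end{thm}

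The uniformity has a consequence which we record first.

\begin{cor}\label{c2}
Let $b_T=(\frac34\log T)^{2/3}$. For every real $x$,
$$
\lim_{T\to\infty}\Pr\Big(\max_{0\le r\le T}{\cal A}(r)\le
b_T+{x-\log(4\pi\sqrt{b_T})\over2\sqrt{b_T}}\Big)=\exp(-e^{-x}).
$$
\end{cor}

\noindent Proof. \quad
As $s\to\infty$ we have $\rho(s)\sim\pi^{-1}s^{1/2}e^{-4s^{3/2}/3}$. Hence
$$
\Xi(s)\sim{e^{-4s^{3/2}/3}\over2\pi},\qquad
\kappa(s)\sim{e^{-4s^{3/2}/3}\over4\pi\sqrt s},\qquad C(s)\to1 .
$$
At the stated level $T\kappa\to e^{-x}$ and $\Xi^2\log T\to0$, so (\ref{4.1})
gives the result. \hfill$\square$

\medskip
Three estimates precede the proof of the theorem. The first is the transition
for the modulus and the phase.

\begin{prop}\label{p2}
Put $\mu=2\sqrt\theta+t/\e$. As $\theta\to\infty$, locally uniformly in $t$,
$$
\e^{-i}\xi^{(i)}(\mu)\to\Xi^{(i)}(t)\quad(i=0,1,2),\qquad
\e^{-1}{M'(\mu)\over M(\mu)}\to{{\cal M}'(t)\over{\cal M}(t)} .
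$$
For each $t_0$ we have, uniformly for $t\ge t_0$ and large $\theta$,
\begin{equation}\label{4.2}
\xi^{(i)}(\mu)=O(\e^ie^{-t})\quad(i=0,1,2),\qquad
M'(\mu)/M(\mu)=O\big(\e(1+|t|)\big).
\end{equation}
\end{prop}

\noindent Proof. \quad
Write $I(\mu)=\frac14\pi^2\e^2m(t)$ and $I(-\mu)=\frac14\e^3n(t)$. Then
(\ref{2.2}) becomes
\begin{equation}\label{4.3}
M(\mu)^2=\e^2\big(m+\e n/\pi^2\big),\qquad
\xi'(\mu)=-{\e n\over\pi^2m+\e n}.
\end{equation}
In $I(\mu)$ substitute $u=\e r/2$. We have $\sinh u\ge u+u^3/6$, and $K_0(v)$ is
bounded above by $\sqrt{\pi/2v}\,e^{-v}$ and asymptotic to it as $v\to\infty$. So
$$
m(t)=\pi^{-3/2}\int_0^\infty r^{-1/2}e^{tr-r^3/12}k_\e(r)\,dr,
$$
where $0<k_\e\le1$ and $k_\e\to1$ locally uniformly on $(0,\infty)$. With
$k_\e=1$ the right hand side is ${\cal M}(t)^2$ \cite[\S9.11]{DLMF}. Hence $m$ and
$m'$ converge locally uniformly to ${\cal M}^2$ and its derivative.

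The part $2\le r\le3$ of the integral shows that $m(t)\ge ce^{2t}$ for
$t\ge t_0$, with $c>0$. Splitting the integral for $m'$ at
$r=\sqrt{24(1+|t|)}$ gives $0\le m'\le\sqrt{24(1+|t|)}\,m+O(1)$, so that
$m'/m=O(1+|t|)$.

In $I(-\mu)$ substitute $u=r/(4\sqrt\theta)$ to get
$$
n(t)=\int_0^\infty K_0\Big(4\sqrt\theta\sinh{r\over4\sqrt\theta}\Big)
e^{-r(1+\e^2t/2)}\,dr .
$$
For $\mu\ge0$ the integrand is at most $K_0(r)$. Thus $n=O(1)$, $n'=O(\e^2)$, and
$n\to\int_0^\infty K_0(r)e^{-r}dr=1$ locally uniformly. Inserting these facts in
(\ref{4.3}) proves the claims about $M'/M$, $\xi'$ and $\xi''$. Those about $\xi$
follow by integrating $\xi'$ from $+\infty$. \hfill$\square$

\medskip
In particular, for integers $k=2\sqrt\theta+t/\e$ with $t\ge t_0$,
\begin{equation}\label{4.4}
\delta_k=O(e^{-t}),\qquad \delta_k-\xi(k)=O(\e e^{-t}),\qquad
\mu_{k+1}-\mu_k=1+O(\e).
\end{equation}
The second estimate concerns $\Phi_b$. Define
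$$
\ell(t)=\int_0^\infty\rho(t+r)\log r\,dr,\qquad
\varphi={{\cal M}'\over{\cal M}}+\Xi'+\ell' .
$$

\begin{lemma}\label{l3}
Let $b=2\sqrt\theta+t/\e$ be an integer with $t\ge t_0$, and let
$|\mu-b|\le1/\e$. For large $\theta$,
\begin{equation}\label{4.5}
(\log\Phi_b)'(\mu)=\xi'(\mu)\log(1/\e)+\e\varphi_b(\mu),\qquad
\varphi_b(\mu)=O(1+|t|).
\end{equation}
If $t$ and $\mu-b$ remain bounded as $\theta\to\infty$, then
$\varphi_b(\mu)-\varphi(t)\to0$.
\end{lemma}

\noindent Proof. \quad
By Lemma \ref{l1},
$$
(\log\Phi_b)'(\mu)={M'(\mu)\over M(\mu)}+\lim_{N\to\infty}
\Big(\xi'(\mu)\log N+\sum_{k=b+1}^N{\xi[\mu_k,\mu,\mu]\over1+\xi[\mu_k,\mu]}\Big).
$$
Put $d_k=1+\e(k-b)$ and $R_k=\xi[\mu_k,\mu,\mu]+\e\xi'(\mu)/d_k$. Then
$$
\xi[\mu_k,\mu]=O(\e/d_k),\qquad \xi[\mu_k,\mu,\mu]=O(\e^2/d_k),\qquad
R_k=O(\e^2/d_k^2).
$$
For $d_k\le5$ these bounds follow from (\ref{4.2}) and the mean value theorem.
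For $d_k>5$ they follow from the definition of the divided differences, since
$\xi=O(1)$, $\xi'=O(\e)$ and $\e(\mu_k-\mu)=d_k+O(1)$.

Replacing the denominators $1+\xi[\mu_k,\mu]$ by $1$ thus changes the sum by
$O(\e^2)$. Also $\sum_{k=b+1}^N\e/d_k=\log(\e N)+O(\e)$ for large $N$. Hence
$$
\e\varphi_b(\mu)={M'(\mu)\over M(\mu)}+\sum_{k>b}R_k+O(\e^2),
$$
which proves (\ref{4.5}). If $t$ and $\mu-b$ are bounded, Proposition \ref{p2}
and dominated convergence show that the Riemann sum $\e^{-1}\sum_kR_k$ differs by
$o(1)$ from
$$
\int_0^\infty\Big({\Xi(t+r)-\Xi(t)-r\,\Xi'(t)\over r^2}+{\Xi'(t)\over1+r}\Big)dr .
$$
Two integrations by parts reduce this to $\Xi'(t)+\ell'(t)$. \hfill$\square$

\medskip
The third estimate concerns the leading term of (\ref{2.5}). From now on
$a=\lfloor2\sqrt\theta+s/\e\rfloor$.

\begin{prop}\label{p3}
For fixed $s$, as $\theta\to\infty$,
\begin{equation}\label{4.6}
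\e\nu_a\to\kappa(s),\qquad Z_a\,\e^{-\xi(a)^2}\to C(s).
\end{equation}
\end{prop}

\noindent Proof. \quad
By Corollary \ref{c1}, $\e\nu_a=\e\sum_{k>a}\delta_k$. The first limit follows
from Proposition \ref{p2}, (\ref{4.4}) and dominated convergence.

For the second, take logarithms in (\ref{3.2}) and integrate (\ref{4.5}) over the
interval $[\mu_k,k]$, which has length $\delta_k$. With $k=2\sqrt\theta+t/\e$ this
gives
$$
\log{Z_k\over Z_{k-1}}=2\big(\xi(k)-\delta_k\big)\log\e+\e f_k,
$$
$$
\e f_k:=-\log g'(\mu_k)+2\log{\Gamma(1+\xi(k))\over\Gamma(1+\delta_k)}
-2\e\int_{\mu_k}^k\varphi_{k-1}(\mu)\,d\mu .
$$
By (\ref{4.2}) and (\ref{4.4}),
\begin{equation}\label{4.7}
\xi(k)-\delta_k=\xi(k)-\xi(\mu_k)=\xi(k)\xi'(k)+O(\e^2e^{-t}).
\end{equation}
Hence $f_k=O((1+|t|)e^{-t})$. For bounded $t$ we have $f_k-f(t)\to0$, where, with
$\psi=\Gamma'/\Gamma$,
$$
f=-\Xi'+2\Xi\Xi'\psi(1+\Xi)-2\Xi\varphi .
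$$
Also (\ref{4.7}) gives $\sum_{k>a}2(\xi(k)-\delta_k)=-\xi(a)^2+O(\e)$. We sum over
$k>a$ and recall that $Z_k\to1$ as $k\to\infty$. The result is
$$
\log Z_a=\xi(a)^2\log\e-\int_s^\infty f(t)\,dt+o(1).
$$

It remains to check that $f=(\log C)'$, since $\log C$ vanishes at $+\infty$. From
$$
{d\over dz}\log G(1+z)=z\psi(1+z)-z-{1\over2}+{1\over2}\log2\pi,
$$
the first two terms of (\ref{1.6}) have derivative
$\Xi'(2\Xi\psi(1+\Xi)-2\Xi-1)$. The third has derivative
$\Xi\rho'/\rho=-2\Xi{\cal M}'/{\cal M}$. The fourth and fifth have derivatives
$2\rho\ell-2\Xi\ell'$ and $-2\rho\ell$. These add up to $f$. \hfill$\square$

\medskip
We can now sum the whole of (\ref{2.5}).

\begin{prop}\label{p4}
For each $s_0$ there are $T_0$ and $C_2$ such that, for $T\ge T_0$ and
$s_0\le s\le\log T$,
$$
\limsup_{\theta\to\infty}\Big|
{P_a(\theta,\e T)\over C(s)T^{-\Xi(s)^2}e^{-\kappa(s)T}}-1\Big|
\le C_2{(\log T)^2\over T}.
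$$
\end{prop}

\noindent Proof. \quad
In this proof $T$ is large, $\theta$ is large depending on $s$ and $T$, and the
implied constants depend only on $s_0$. Put $\tau=\e T$ and
$$
j=\lfloor\Xi(s)+\tfrac14\rfloor,\quad b=a+j,\quad \delta=\delta_b,\quad
\gamma=\delta-j,\quad \Lambda=\Xi(s_0)^2+3,\quad
K=\Big\lfloor{\Lambda\log T\over\e T}\Big\rfloor .
$$
Then $j=O(1)$. Since $\delta\to\Xi(s)$, we have $-0.3\le\gamma\le0.8$.

Call $S$ {\it near} if $U,V\subset X=\{\frac12,\dots,K-\frac12\}$. Any other $S$ has
$|\lambda|\ge K-j$. By (\ref{2.6}) these other sets contribute at most
$e^{-\tau\nu_a-\tau(K-j)}$ to (\ref{2.5}), and this tends to
$e^{-\kappa(s)T}T^{-\Lambda}$. As $C$ is bounded below on $[s_0,\infty)$, the
relative error made in dropping them is $O(T^{-3})$. It is therefore enough to
estimate
\begin{equation}\label{4.8}
Z_ae^{-\tau\nu_a}{\cal S},\qquad
{\cal S}:=\sum_{S\ {\rm near}}{W(S)\over W(S_0)}e^{-\tau(E(S)-\nu_a)} .
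\end{equation}

We first move the nodes to the integers. For distinct indices $k,l$ within
distance $K$ of $b$, (\ref{4.4}) gives $\mu_k-\mu_l=(k-l)(1+O(\e))$. So
$E(S)-\nu_a=|\lambda|(1+O(\e))$ for near $S$. Replacing each $\mu_k$ by $k$ in the
first factor of (\ref{3.4}) multiplies it by $\exp O(\e(|U|+|V|)^2)$, which by
(\ref{3.3}) is $\exp O(\e(1+|\lambda|))$.

Let ${\cal S}(A,B;\tau')$ denote the sum (\ref{3.8}) with weights
$A_xe^{-\tau'x}$ and $B_ye^{-\tau'y}$, divided by its term $(\emptyset,V_0)$. All
terms are nonnegative, so there is a constant $C_3$ for which
\begin{equation}\label{4.9}
e^{-C_3\e}\,{\cal S}\big(A,B;\e(T+C_3)\big)\le{\cal S}\le
e^{C_3\e}\,{\cal S}\big(A,B;\e(T-C_3)\big).
\end{equation}
Below $\tau'$ stands for either of $\e(T\pm C_3)$.

Next we replace the weights (\ref{3.5}) by (\ref{3.6}). Since $|V|-|U|$ is fixed,
we may divide every $A_x$ and multiply every $B_y$ by $\Phi_b(\mu_b)^2$ without
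changing ${\cal S}(A,B;\tau')$, and we do so. Let $k=b+\frac12\pm x$ with $x\in X$.
Then $\gamma_k-\gamma=O(\e x)$ and $g'(\mu_k)=1+O(\e)$. Lemma \ref{l3} and the
estimate $\psi(z)=\log z+O(1)$ for $z\ge0.2$ give
\begin{align*}
\log{\Phi_b(\mu_k)\over\Phi_b(\mu_b)}
&=(\gamma_k-\gamma)\log(1/\e)+O(\e x\log T),\\
\log{\Gamma(x+\frac12\mp\gamma_k)\over\Gamma(x+\frac12\mp\gamma)}
&=\mp(\gamma_k-\gamma)\log x+O(\e x).
\end{align*}
In (\ref{3.5}) the two main terms combine into
$\pm2(\gamma_k-\gamma)\log(1/\e x)$. Apart from the squared sine, the weights
(\ref{3.5}) and (\ref{3.6}) thus differ by a factor whose logarithm is
\begin{equation}\label{4.10}
O\Big(\e x\Big(\log{1\over\e x}+\log T\Big)\Big)
=O\Big({(\log T)^2\over T}\Big({x\over K}\Big)^{0.9}\Big).
\end{equation}
The squared sines differ by $O(\e x)$. The ratios of gamma functions in
(\ref{3.6}) are $O(x^{-2\gamma})$ and $O(y^{2\gamma})$ respectively.

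Lemma \ref{l2} therefore applies with $\eta=O((\log T)^2/T)$, and it still applies
after the factors $e^{-\tau'x},e^{-\tau'y}\le1$ are inserted. The term
$(\emptyset,V_0)$ involves only $j$ of the $B_y$, and is controlled directly by
(\ref{4.10}). Hence
\begin{equation}\label{4.11}
{\cal S}(A,B;\tau')={\cal S}(A^0,B^0;\tau')
\Big(1+O\Big({(\log T)^2\over T}\Big)\Big).
\end{equation}

Finally, ${\cal S}(A^0,B^0;\tau')$ is the part of the sum (\ref{3.7}) which comes
from near sets. The omitted partitions have $|\lambda|\ge K-j$, so their total is
at most
$$
e^{-\tau'(K-j)/2}(1-e^{-\tau'/2})^{-\delta^2}
=O(T^{-3/2})\,(1-e^{-\tau'})^{-\delta^2}.
$$
Together with (\ref{4.9}) and (\ref{4.11}) this shows that
$$
{\cal S}=(\e T)^{-\delta^2}\Big(1+O\Big({(\log T)^2\over T}\Big)\Big).
$$
Since $\delta=\xi(a)+O(\e)$, we have $\e^{\xi(a)^2-\delta^2}\to1$. Substitution in
(\ref{4.8}) and use of Proposition \ref{p3} complete the proof. \hfill$\square$

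\medskip
\noindent Proof of Theorem \ref{t1}. \quad
Fix $T$. By (\ref{1.2}) and (\ref{2.1}), $P_a(\theta,\e T)\to p(s;T)$ whenever $s$
is a continuity point of the distribution function $p(\cdot\,;T)$. At such points
the bound $p(s;T)\le e^{-\kappa(s)T}$ follows from Corollary \ref{c1} and
Proposition \ref{p3}, and (\ref{4.1}) follows from Proposition \ref{p4}.
Continuity points are dense, $p(\cdot\,;T)$ is right continuous, and $\Xi$,
$\kappa$ and $C$ are continuous. So both statements hold at the remaining values
of $s$, with the same constants. \hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{An67} P.W. Anderson, Infrared catastrophe in Fermi gases with local
scattering potentials, {\it Phys. Rev. Lett.} {\bf 18} (1967), 1049--1051.
\bibitem{BDJ99} J. Baik, P. Deift and K. Johansson, On the distribution of the
length of the longest increasing subsequence of random permutations,
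{\it J. Amer. Math. Soc.} {\bf 12} (1999), 1119--1178.
\bibitem{BB24} R. Basu and S. Bhattacharjee, Limit theorems for extrema of Airy
processes, preprint (2024).
\bibitem{BF03} A. Borodin and P.J. Forrester, Increasing subsequences and the
hard-to-soft edge transition in matrix ensembles, {\it J. Phys. A} {\bf 36}
(2003), 2963--2981.
\bibitem{BO06} A. Borodin and G. Olshanski, Stochastic dynamics related to
Plancherel measure on partitions, {\it Amer. Math. Soc. Transl. Ser. 2}
{\bf 217} (2006), 9--21.
\bibitem{CQR13} I. Corwin, J. Quastel and D. Remenik, Continuum statistics of the
Airy$_2$ process, {\it Comm. Math. Phys.} {\bf 317} (2013), 347--362.
\bibitem{DV21} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest
increasing subsequence, arXiv:2104.08210.
\bibitem{DLMF} {\it NIST Digital Library of Mathematical Functions},
dlmf.nist.gov.
\bibitem{FF13} P.L. Ferrari and R. Frings, On the spatial persistence for Airy
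processes, {\it J. Stat. Mech.} (2013), P02001.
\bibitem{FL24} P.L. Ferrari and M. Liu, Exact decay of the persistence
probability in the Airy$_1$ process, preprint (2024).
\bibitem{GLMS19} T. Gauti\'e, P. Le Doussal, S.N. Majumdar and G. Schehr,
Non-crossing Brownian paths and Dyson Brownian motion under a moving boundary,
{\it J. Stat. Phys.} {\bf 177} (2019), 752--805.
\bibitem{Ge15} M. Gebert, The asymptotics of an eigenfunction-correlation
determinant for Dirac-$\delta$ perturbations, {\it J. Math. Phys.} {\bf 56}
(2015), 072110.
\bibitem{KOV93} S. Kerov, G. Olshanski and A. Vershik, Harmonic analysis on the
infinite symmetric group. A deformation of the regular representation,
{\it C. R. Acad. Sci. Paris S\'er. I} {\bf 316} (1993), 773--778.
\bibitem{KKMST11} N. Kitanine, K.K. Kozlowski, J.M. Maillet, N.A. Slavnov and
V. Terras, A form factor approach to the asymptotic behavior of correlation
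functions in critical models, {\it J. Stat. Mech.} (2011), P12010.
\bibitem{Ma95} I.G. Macdonald, {\it Symmetric functions and Hall polynomials},
2nd ed., Oxford University Press, 1995.
\bibitem{ND69} P. Nozi\`eres and C.T. De Dominicis, Singularities in the X-ray
absorption and emission of metals. III, {\it Phys. Rev.} {\bf 178} (1969),
1097--1107.
\bibitem{PS02} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and
the Airy process, {\it J. Stat. Phys.} {\bf 108} (2002), 1071--1106.
\bibitem{TS12} K.A. Takeuchi and M. Sano, Evidence for geometry-dependent
universal fluctuations of the Kardar--Parisi--Zhang interfaces in liquid-crystal
turbulence, {\it J. Stat. Phys.} {\bf 147} (2012), 853--890.
\bibitem{Wa44} G.N. Watson, {\it A treatise on the theory of Bessel functions},
2nd ed., Cambridge University Press, 1944.
\end{thebibliography}

\end{document}
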